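\documentclass{amsart}
\usepackage{amssymb}

\newcommand\R{\mathbb{R}}
\newcommand\Hs{\mathcal{H}}
\newcommand\En{\mathbf{E}}
\newcommand\Sz{\mathcal{E}}
\newcommand\Nw{\mathcal{N}}
\newcommand\one{\mathbf{1}}
\newcommand\tr{\operatorname{tr}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\dv{\operatorname{div}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Scattering without symmetry]{Scattering at critical regularity for defocusing energy-subcritical wave equations on $\R^{3}$ without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\frac{19}{5}<p<5$ and let $s=\frac32-\frac{2}{p-1}$ be the critical exponent. We prove that the solution of
\[
\partial_{tt}u-\Delta u=-|u|^{p-1}u,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1)
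\]
on $\R^3$ is global and scatters whenever $u_0$ and $(-\Delta)^{-1/2}u_1$ belong to $H^{s}$. No symmetry, smallness or spatial weight is assumed. The proof rests on an approximate interaction Morawetz inequality, which is iterated in a family of Lorentz frames.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real-valued solutions of the defocusing wave equation on $\R^3$
\begin{equation}\label{NLW}
\Box u+f(u)=0,\qquad u[0]=(u_0,u_1),\qquad f(u):=|u|^{p-1}u,
\end{equation}
where $3\le p<5$, $\Box:=\partial_{tt}-\Delta$ and $u[t]:=(u(t),\partial_tu(t))$. The conserved energy is
\[
\En(u[t]):=\int_{\R^3}\tfrac12(\partial_tu)^2+\tfrac12|\nabla u|^2+F(u)\,dx,\qquad F(u):=\tfrac{1}{p+1}|u|^{p+1}.
\]
Let $\Hs^\sigma:=\dot H^\sigma\times\dot H^{\sigma-1}$ and
\[
s:=\frac32-\frac2{p-1},\qquad \kappa:=2(1-s)=\frac{5-p}{p-1}.
\]
The scaling
\begin{equation}\label{Scal}
u\mapsto\lambda^{\frac{2}{p-1}}u(\lambda t,\lambda x)
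\end{equation}
preserves the equation and the $\Hs^s$ norm, and multiplies the energy by $\lambda^\kappa$.

The problem is locally well-posed in $\Hs^s$ (see \cite{ls} and \cite[Section 2]{dlmm}). The maximal solution is continuous in $\Hs^s$, and its Strichartz norms of regularity $s$ are finite on compact subintervals of its lifespan. If its $L^{2(p-1)}_{t,x}$ norm is finite on all bounded subintervals, then it is global. If that norm is finite on $\R^{1+3}$, then it \emph{scatters}: there are free waves $u_\pm$ with $\|u[t]-u_\pm[t]\|_{\Hs^s}\to0$ as $t\to\pm\infty$. All data in $\Hs^s$ are conjectured to give global scattering solutions, although no conserved quantity controls this norm.

Global existence below the energy norm, at regularities strictly above $s$, was obtained by Kenig, Ponce and Vega \cite{kpv}, and for the cubic equation also by Gallagher and Planchon \cite{gp}, Bahouri and Chemin \cite{bc} and Roy \cite{roy1,roy2}. In \cite{roy1} the Morawetz--Strauss inequality is used to limit the growth of an almost conserved energy. That inequality is centered at a point, which suits radial data. The radial case of the conjecture has since been settled by Dodson \cite{d1,d2}. Without symmetry, Dodson \cite{d3} proved global existence in a smaller critical space of Besov type, and Dodson, Lawrie, Mendelson and Murphy \cite{dlmm} proved scattering for $3<p<5$ under the assumption that the $\Hs^s$ norm stays bounded. The unconditional large data scattering theory requires spatial decay. It goes back to Strauss \cite{strauss} and to Ginibre and Velo \cite{gvconf}. Shen \cite{shen2} lowered the hypothesis to finiteness of the energy with a weight $\langle x\rangle^k$, $k>\frac{5-p}2$. For arbitrary data of finite energy he proved scattering outside light cones \cite{shen3}.

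Our main result is a scattering theorem in unweighted Sobolev spaces at the critical regularity. Put
\[
\sigma_p:=\frac14\quad\text{if }p\le\frac{21}5,\qquad \sigma_p:=\frac32-\frac{4(6-p)}{p+3}\quad\text{if }p>\frac{21}5 .
\]

\begin{thm}\label{Main}
Let $\frac{19}5<p<5$ and $(u_0,u_1)\in\Hs^s$. Then the solution $u$ of \eqref{NLW} is global. If $(u_0,u_1)$ also belongs to $\Hs^\sigma$ for some $0\le\sigma<\sigma_p$, then $u\in L^{2(p-1)}(\R^{1+3})$ and $u$ scatters in both time directions.
\end{thm}

The quartic equation is included. The second hypothesis restricts only the low frequencies. It holds if $u_0,(-\Delta)^{-1/2}u_1\in H^s$, and in particular for all compactly supported data in $\Hs^s$. The theorem falls short of the full conjecture in two respects: we do not remove this hypothesis, and we do not reach $p\le\frac{19}5$. For solutions of finite energy we can show, with no further hypothesis, that scattering can fail only at frequency zero.

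\begin{thm}\label{Fin}
Let $\frac{19}5<p<5$ and let $u$ be a solution of \eqref{NLW} of finite energy. There are free waves $u_\pm$ with data in $\Hs^1$ such that, for every $N>0$,
\[
\lim_{t\to\pm\infty}\|P_{>N}(u[t]-u_\pm[t])\|_{\Hs^1}=0 .
\]
\end{thm}

Here and below $P_N$, $P_{\le N}$ and $P_{>N}$ are smooth Littlewood--Paley projections, and $D:=(-\Delta)^{1/2}$. The constants in $\lesssim$ depend only on $p$ and on the auxiliary exponents, unless a subscript indicates otherwise. We write $L^qL^r$ for $L^q_tL^r_x$. A pair $(q,r)$ is \emph{$\sigma$-admissible} if $q>2$, $r<\infty$, $\frac1q+\frac1r\le\frac12$ and $\frac1q+\frac3r=\frac32-\sigma$.

We use two standard facts.

\begin{prop}[\textbf{Strichartz estimates} \cite{gvstr,ls}]
If $0\le\sigma\le1$ and $(q,r)$ is $\sigma$-admissible, then
\[
\|w\|_{L^qL^r}+\sup_t\|w[t]\|_{\Hs^\sigma}\lesssim Y_\sigma(w):=\|w[0]\|_{\Hs^\sigma}+\|\Box w\|_{L^1\dot H^{\sigma-1}} .
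\]
\end{prop}

An \emph{energy solution} on an interval $I$ of
\begin{equation}\label{Forced}
\Box v+f(v)=G
\end{equation}
is a solution with $v[\cdot]\in C(I;\Hs^1)$, $v\in C(I;L^{p+1})$ and $f(v),G\in L^1_{\rm loc}L^2$.

\begin{prop}[\textbf{Energy solutions}, see \cite{gvkg}]\label{EnSol}
Data of finite energy and $G\in L^1L^2$ determine a unique global energy solution of \eqref{Forced}. It depends continuously on the data and on $G$, and it has finite speed of propagation. It retains $H^2\times H^1$ regularity if $G\in C_c^\infty$. On any interval $I$ the function $\En(v[t])^{1/2}$ varies by at most $\|G\|_{L^1L^2(I)}$, and for almost every $(t,x)$
\begin{equation}\label{Flux}
\int_{\{y:\,t\pm|y|\in I\}}F(v)(t\pm|y|,x+y)\,dy\lesssim\sup_I\En(v[\cdot])+\iint_{I\times\R^3}|G\,\partial_tv| .
\end{equation}
\end{prop}

Next we introduce the quantities used throughout. The level sets of $v$ are measured by
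\[
\Lambda_\delta(v,\eta):=\int_I\big|\{x:|v(t,x)|>\eta\}\big|^\delta\,dt,\qquad 0<\delta\le1 .
\]
For $K\subset\R^{1+3}$ let $\mathcal A(K)$ be the essential supremum, over $(t,x)$ and both signs, of the measure of $\{y:(t\pm|y|,x+y)\in K\}$. Given $\frac{19}5<p<5$ and $0\le\sigma<\sigma_p$, we define a norm $\|\cdot\|_*$ on functions on $\R^{1+3}$ and an exponent $\sigma_*>\sigma$ as follows.
\begin{itemize}
\item If $p\le\frac{21}5$, then $\|w\|_*:=\sup_K\mathcal A(K)^{-1/4}\|w\|_{L^2(K)}$ and $\sigma_*:=\frac14$.
\item If $p>\frac{21}5$, then $\|w\|_*:=\|w\|_{L^{a_*}_{t,x}}$ and $\sigma_*:=\frac32-\frac4{a_*}$, where $4<a_*<\frac{p+3}{6-p}$ is chosen so that $\sigma_*>\sigma$.
\end{itemize}
Let $a:=3p-7$ and $\sigma_a:=\frac32-\frac4a$. One checks that
\begin{equation}\label{Expo}
\max\Big(4,\frac8{6-p}\Big)<a<2(p-1)<8,\qquad\sigma_*<\sigma_a<s .
\end{equation}
For $E>0$ put
\[
\Nw_E(w):=E^{c_1}\|w\|_{L^a_{t,x}}+E^{c_2}\|w\|_*,\qquad c_1:=\frac{s-\sigma_a}\kappa,\quad c_2:=\frac{s-\sigma_*}\kappa .
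\]
This quantity is unchanged if $w$ is rescaled by \eqref{Scal} and $E$ is multiplied by $\lambda^\kappa$.

We end the introduction with an outline of the argument and its sources. We write $u=v+w$, where $w$ is small and $v$ has finite energy, in the spirit of \cite{bourg,gp,d1}. The nonlinearity is divided according to the relative size of $v$ and $w$, so that $v$ solves \eqref{Forced} with $|G|\lesssim|v|^{p-1}|w|$. At the critical regularity there is no power of a frequency cutoff to spare. We therefore need spacetime bounds for $v$ that depend on its energy alone.

For the Schr\"odinger equation, translation invariant bounds come from the interaction Morawetz inequality of Colliander, Keel, Staffilani, Takaoka and Tao \cite{ckstt}. Tao \cite{tao} notes the lack of a good analogue for the wave equation, apart from the Glimm functional in one dimension. One obstacle is that the stress-energy tensor is not a positive matrix, as Serre \cite{serre} observed in his work on positive divergence-free tensors. We show that it is almost positive after averaging at large scales, because $p<5$. This bounds the number of balls in which the energy-momentum vector has a large Minkowski length. On the other balls a Lorentz transformation lowers the energy, and we argue by induction. To prove scattering we pass to hyperbolic coordinates, as Shen \cite{shen1} and Dodson \cite{d1} did for radial solutions, and apply our estimates in the rest frame of each unit hyperbolic ball.

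Section \ref{sec:main} derives both theorems from four propositions. Three of them are proved in Sections \ref{sec:trace}, \ref{sec:acl} and \ref{sec:decay}. The remaining one, on level sets, is the core of the paper and occupies Sections \ref{sec:small}, \ref{sec:mor} and \ref{sec:large}.

\section{Proof of global well-posedness and scattering}\label{sec:main}

The first proposition holds for all $3\le p<5$. In the other three, $\frac{19}5<p<5$.

\begin{prop}[\textbf{Level set estimates}]\label{Level}
Let $v$ be an energy solution of \eqref{Forced} on $I$ with $\sup_I\En(v[\cdot])+\|G\|_{L^1L^2}^2\le1$. Let $0<\delta\le1$ and $\epsilon>0$. Then, uniformly in $I$,
\begin{align}
\Lambda_\delta(v,\eta)&\lesssim\eta^{-2-6\delta}&&\text{if $\eta\ge1$ or $\delta>\tfrac12$},\label{La}\\
\Lambda_\delta(v,\eta)&\lesssim\eta^{-(7-p)-7\delta}&&\text{if }\eta\le1,\label{Lb}\\
\Lambda_1(v,\eta)&\lesssim\eta^{-(p+3)-\epsilon}&&\text{if }\eta\le1.\label{Lc}
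\end{align}
In particular $\|v\|_{L^q(I\times\R^3)}\lesssim1$ for $p+3<q<8$.
\end{prop}

\begin{prop}[\textbf{Trace estimate}]\label{Trace}
For every $N>0$ we have
\[
\Nw_{N^\kappa}(w)\lesssim Y_s(w)+N^{s-\sigma}Y_\sigma(w).
\]
\end{prop}

The function $v$ will solve
\begin{equation}\label{Veq}
\Box v+\Phi(v,w)=0,\qquad\Phi(v,w):=\sgn(v+w)\big(|v+w|^p-|2w|^p\big)_+ .
\end{equation}
We have $\Phi=0$ when $|v|\le|w|$. Hence $|\partial_v\Phi|\le p|2v|^{p-1}$, uniformly in $w$. For any measurable $w$, the usual contraction argument in $L^pL^{2p}$ therefore gives local energy solutions of \eqref{Veq}, on an interval whose length depends only on the energy. It also gives uniqueness in truncated light cones. Treating $|v|\le3|w|$ and $|v|>3|w|$ separately, we see that these solutions satisfy \eqref{Forced} with
\begin{equation}\label{Gbd}
|G|=|f(v)-\Phi(v,w)|\lesssim|v|^{p-1}|w| .
\end{equation}

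\begin{prop}[\textbf{Almost conservation law}]\label{ACL}\leavevmode
\begin{enumerate}
\item[(i)] Let $v$ be an energy solution of \eqref{Forced} on $I$ with $\sup_I\En(v[\cdot])+\|G\|_{L^1L^2}^2\le E$. Then for every $w$
\[
\big\||v|^{p-1}w\big\|_{L^1L^2(I)}\lesssim E^{1/2}\Nw_E(w).
\]
If $v$ is fixed and the left side is restricted to $|t|\ge T$, the constant tends to $0$ as $T\to\infty$.
\item[(ii)] There is $\epsilon_0>0$ with the following property. If $\Nw_E(w)\le\epsilon_0$, then every energy solution of \eqref{Veq} with $\En(v[t_0])\le E$ extends to $\R$ and satisfies
\[
\sup_t\En(v[t])\le2E,\qquad\|G\|_{L^1L^2}\lesssim E^{1/2}\Nw_E(w).
\]
\end{enumerate}
\end{prop}

\begin{prop}[\textbf{Decay of the potential energy}]\label{Decay}
There is $\epsilon_1\in(0,\epsilon_0]$ with the following property. If $\Nw_E(w)\le\epsilon_1$ and $v$ is an energy solution of \eqref{Veq} with compactly supported data of energy at most $E$, then $v\in L^{p+1}(\R^{1+3})$.
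\end{prop}

It is essential that $\epsilon_1$ does not depend on the size of the support. We now prove Theorem \ref{Main} in four steps. When only global existence is claimed we take $\sigma=0$.

\begin{enumerate}
\item \textbf{Splitting of the data}. Let $A:=1+\|u[0]\|_{\Hs^s}$, $v[0]:=P_{\le N}u[0]$ and $w[0]:=u[0]-v[0]$. By the Sobolev and Bernstein inequalities,
\begin{equation}\label{Data}
\En(v[0])<E:=C_AN^\kappa,\qquad\|w[0]\|_{\Hs^s}+N^{s-\sigma}\|w[0]\|_{\Hs^\sigma}<\varepsilon,
\end{equation}
where $C_A$ depends only on $A$, and $\varepsilon$ is as small as we like once $N$ is large. If $u[0]\in\Hs^\sigma$, then $v[0]\in\Hs^\sigma\cap\Hs^1$. The space $C_c^\infty\times C_c^\infty$ is dense there and the conditions \eqref{Data} are open. In that case we modify the splitting so that $v[0]$ has compact support.

\item \textbf{Splitting of the solution}. Let $I$ be the lifespan of $u$, and extend $u$ by zero outside $I$. We define $w$ on $\R^{1+3}$ by
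\[
\Box w+g(u,w)=0,\qquad g(u,w):=\sgn(u)\min(|u|,2|w|)^p .
\]
Note that $|g|\lesssim|w|^p$ and $|\partial_wg|\lesssim|w|^{p-1}$, uniformly in $u$. For $0\le\mu\le1$ let $\frac3{b_\mu}=\frac52-\mu$, so that $L^{b_\mu}\subset\dot H^{\mu-1}$. Since $p\ge\frac{11}3$, the pair $(p,pb_\mu)$ is $\frac{(p-1)s+\mu}{p}$-admissible. Hence
\[
\|g(u,w)\|_{L^1\dot H^{\mu-1}}\lesssim\|w\|_{L^pL^{pb_\mu}}^p\lesssim Y_s(w)^{p-1}Y_\mu(w).
\]
A contraction in the norm $Y_s$ gives a global solution with $Y_s(w)+N^{s-\sigma}Y_\sigma(w)\le2\varepsilon$. By Proposition \ref{Trace}, $\Nw_E(w)\lesssim_A\varepsilon$. We fix $\varepsilon$ so small that $\Nw_E(w)\le\epsilon_1$.

\item \textbf{Boundedness of the energy}. On $I$ the function $v:=u-w$ solves \eqref{Veq} and belongs locally in time to $X:=L^pL^{pb_s}$. Thus $\Box v+Vv=0$, where $|V|\lesssim|v|^{p-1}$ belongs locally in time to $L^{\frac p{p-1}}L^{\frac{3p}{p+1}}$. Multiplication by a function in this space maps $X$ to $L^1L^{b_s}$, and it maps $L^pL^{\frac{6p}{p-2}}$ to $L^1L^2$. The pair $(p,\frac{6p}{p-2})$ is $1$-admissible. So on short intervals the Picard iteration for this linear equation converges in both $Y_s$ and $Y_1$, and $v$ is an energy solution of \eqref{Veq} on $I$. Propositions \ref{ACL} and \ref{Level}, together with \eqref{Scal}, now give
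\[
v\in L^\infty L^{p+1}(I),\qquad v\in L^q(I\times\R^3)\quad\text{for }p+3<q<8 .
\]

\item \textbf{Conclusion}. We have $p+1<2(p-1)<p+3$ and $w\in L^{2(p-1)}(\R^{1+3})$. By interpolation the $L^{2(p-1)}_{t,x}$ norm of $u$ is finite on bounded subintervals of $I$, so $I=\R$. If $u[0]\in\Hs^\sigma$, then Proposition \ref{Decay} gives $v\in L^{p+1}(\R^{1+3})$. Hence $u\in L^{2(p-1)}(\R^{1+3})$, and $u$ scatters. \qed
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{Fin}]
Take $\sigma=0$. For a Schwartz function $h$ with $\|h\|_{L^2}=1$ write $e^{-itD}P_{>N}h=\sum_j\partial_jw_j$, where $w_j:=\partial_j\Delta^{-1}e^{-itD}P_{>N}h$. Then $Y_0(w_j)+Y_s(w_j)\lesssim_N1$. An integration by parts gives
\[
\Big|\Big\langle P_{>N}\int_{t_1}^{t_2}e^{itD}f(u)\,dt,\,h\Big\rangle\Big|\lesssim\|\nabla u\|_{L^\infty L^2}\sum_j\big\||u|^{p-1}w_j\big\|_{L^1L^2([t_1,t_2])}.
\]
By Propositions \ref{Trace} and \ref{ACL}(i), the right side tends to $0$ as $t_1,t_2\to\pm\infty$, uniformly in $h$. Now pull $u[t]$ back to time $0$ by the free flow. The resulting family is bounded in $\Hs^1$, and by Duhamel's formula its image under each $P_{>N}$ converges strongly. So the family converges weakly in $\Hs^1$, and we take its limit as $u_\pm[0]$.
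\end{proof}

\section{Proof of the trace estimate}\label{sec:trace}

By scaling we may take $N=1$. The $L^a$ and $L^{a_*}$ norms are Strichartz norms whose regularity lies between $\sigma$ and $s$. It remains to bound $\|w\|_*$ when $p\le\frac{21}5$. Since $\sigma<\frac14<s$, Duhamel's formula and Minkowski's inequality reduce this to
\begin{equation}\label{TT}
\|e^{itD}P_Mh\|_{L^2(K)}\lesssim\big(M\mathcal A(K)\big)^{1/4}\|h\|_{L^2}
\end{equation}
for dyadic $M$. We use a $TT^*$ argument of Stein--Tomas type. The convolution kernel of $e^{itD}P_M^2$ has the form
\[
M^2|x|^{-1}\big[\phi(M(t+|x|))-\phi(M(t-|x|))\big]
\]
with $\phi$ Schwartz. It is therefore bounded by $CM^2|t|^{-1}(1+M||t|-|x||)^{-2}$.

The part $|t|\le R$ of the kernel has norm $O(R)$ on $L^2(\R^{1+3})$, because $e^{itD}$ is unitary. For the part $|t|>R$ we apply Schur's test on $K$, integrating first over the cones $\pm t=|x|+c$ and then in $c$. This gives the norm $O(M\mathcal A(K)/R)$ on $L^2(K)$. The choice $R=(M\mathcal A(K))^{1/2}$ proves \eqref{TT}. \qed

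\section{Proof of the almost conservation law}\label{sec:acl}

We prove (i). By scaling we may take $E=1$. Let $K_\eta:=\{|v|>\eta\}\subset I\times\R^3$. Then
\[
\big\||v|^{p-1}w\big\|_{L^1L^2}\lesssim\sum_{\eta\in2^{\mathbb Z}}X_\eta,\qquad X_\eta:=\eta^{p-1}\|\one_{K_\eta}w\|_{L^1L^2}.
\]
For $d>2$, H\"older's inequality gives
\begin{equation}\label{Hol}
\|\one_{K_\eta}w\|_{L^1L^2}\le\Lambda_{\delta(d)}(v,\eta)^{1-\frac1d}\|w\|_{L^d_{t,x}},\qquad\delta(d):=\frac{d-2}{2(d-1)} .
\end{equation}
There are three cases. In each, $\epsilon>0$ is small.

\begin{itemize}
\item \textbf{Case 1}: $\eta\ge1$. By \eqref{La} and \eqref{Hol}, $X_\eta\lesssim\eta^{p-6+8/a}\|w\|_{L^a}$. The exponent is negative by \eqref{Expo}.

\item \textbf{Case 2}: $\eta<1$ and $p>\frac{21}5$. The function $\delta\mapsto\Lambda_\delta$ is log-convex. Interpolate \eqref{Lb} for $\delta$ near $0$ with \eqref{La} for $\delta$ just above $\frac12$. This gives $\Lambda_\delta\lesssim\eta^{-(7-p)(1-2\delta)-10\delta-\epsilon}$ for $0<\delta<\frac12$. By \eqref{Hol} with $d=a_*$,
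\[
X_\eta\lesssim\eta^{p-6+\frac{p+3}{a_*}-\epsilon}\|w\|_* .
\]
The exponent is positive by the choice of $a_*$.

\item \textbf{Case 3}: $\eta<1$ and $p\le\frac{21}5$. At the times when the slice of $K_\eta$ has volume at most $1$ we use \eqref{Hol} with $d=a$. There we may replace $\delta(a)$ by $\epsilon$. The remaining times form a set of measure at most $\Lambda_\epsilon(v,\eta)$, on which we use the Cauchy--Schwarz inequality in $t$. By \eqref{Flux}, $\mathcal A(K_\eta)\lesssim\eta^{-(p+1)}$. Using \eqref{Lb} and $a<8$ we find
\begin{align*}
X_\eta&\lesssim\eta^{p-1-\frac78(7-p+7\epsilon)}\|w\|_{L^a}+\eta^{p-1-\frac12(7-p+7\epsilon)-\frac{p+1}4}\|w\|_*\\
&\lesssim\eta^{\frac{5p-19}4-7\epsilon}\,\Nw_1(w).
\end{align*}
The exponent is positive because $p>\frac{19}5$.
\end{itemize}
Summing over $\eta$ proves the estimate. If we restrict to $|t|\ge T$, then each $\Lambda_\delta(v,\eta)$ tends to $0$ as $T\to\infty$. The last assertion of (i) follows by dominated convergence in the sum.

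We prove (ii). On an interval containing $t_0$ where $\|G\|_{L^1L^2}\le\frac13E^{1/2}$, the energy is at most $2E$. By (i) and \eqref{Gbd} we then have $\|G\|_{L^1L^2}\lesssim E^{1/2}\Nw_E(w)$, which is below $\frac16E^{1/2}$ if $\epsilon_0$ is small. A continuity argument and the local theory for \eqref{Veq} finish the proof. \qed

\section{Proof of the decay of the potential energy}\label{sec:decay}

We first record how $\Nw_E$ behaves under a Lorentz transformation with Lorentz factor $\gamma$. Spacetime Lebesgue norms are invariant. On a light cone the measure $dy/|y|$ is invariant and $|y|$ changes by a factor at most $2\gamma$, so $\mathcal A(K)$ changes by a factor at most $2\gamma$. Also $c_2>\frac12$ when $p\le\frac{21}5$. In both cases, therefore, $\|w\|_*$ grows by a factor $O(\gamma^{c_2/2})$. Writing $\Nw'$ for the quantity computed in the new coordinates, we get
\begin{equation}\label{Nboost}
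\Nw'_M(w)\lesssim\big((M/E)^{c_1}+(M/E)^{c_2}\gamma^{c_2/2}\big)\Nw_E(w).
\end{equation}

By Proposition \ref{ACL}, $v$ is global, its energy is at most $2E$, and $\|G\|_{L^1L^2}\lesssim E^{1/2}$. By scaling and translation we may assume that the data are given at $t=1$ and supported in $|x|\le\frac1{100}$. Then $v$ is supported in $|x|\le|t-1|+\frac1{100}$. By time reversal it suffices to treat $t\ge1$.

The function $v$ is an energy solution in every Lorentz frame. Indeed, on bounded sets Duhamel's formula dominates $|v|$ by an integral of absolute values of free waves with integrable $\Hs^1$ norms. So in any frame $v\in L^5L^{10}$ locally, and hence $f(v),\Box v\in L^1L^2$ locally. Since $v\in H^1_{\rm loc}(\R^{1+3})$, the claim follows from the linear theory.

\smallskip
\textbf{First step: the hyperbolic energy}. Inside the forward light cone write $(t,x)=e^\tau y$, where $y$ lies on the unit hyperboloid $\mathbb H^3$. Then $dt\,dx=e^{4\tau}d\tau\,dy$. On the support of $v$ we have $y_0\lesssim e^\tau$ for $\tau\ge-2$, because $t-|x|\ge\frac12$ when $t\ge1$. The function $\phi:=e^\tau v$ satisfies
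\[
\phi_{\tau\tau}-\Delta_{\mathbb H^3}\phi-\phi+e^{(3-p)\tau}f(\phi)=e^{3\tau}G .
\]
Put
\[
\mathcal D(\tau):=\int_{\mathbb H^3}\tfrac12\big(\phi_\tau^2+|\nabla\phi|^2-\phi^2\big)+e^{(3-p)\tau}F(\phi)\,dy,\qquad\mathcal I(\tau):=\mathcal D(\tau)+\|\phi(\tau)\|_{L^2}^2 .
\]
Since $-\Delta_{\mathbb H^3}\ge1$, we have $\|\phi_\tau\|_{L^2}^2\le2\mathcal D$. Mollifying $v$ shows that $\mathcal D$ is absolutely continuous, after modification on a null set, with
\begin{equation}\label{Dder}
\mathcal D'=-(p-3)\int e^{(3-p)\tau}F(\phi)\,dy+\int e^{3\tau}G\phi_\tau\,dy .
\end{equation}
Define
\[
W(\tau_1):=\int_{-2}^{\tau_1}\!\!\int e^{3\tau}|G\phi_\tau|\,dy\,d\tau=\iint_{-2\le\tau\le\tau_1}|G|\,|t\partial_tv+x\cdot\nabla v+v|\,dx\,dt .
\]
The part of the support with $-2\le\tau\le1$ lies in a fixed compact subset of the open cone. Hence $\int_{-2}^1\mathcal I\,d\tau+W(1)\lesssim E$. Suppose that $\tau_1\ge1$ and
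\begin{equation}\label{Boot}
W(\tau_1)\le W(1)+E .
\end{equation}
Then \eqref{Dder} gives $\mathcal D\lesssim E$ on $[-2,\tau_1]$. Integrating the bound for $\|\phi_\tau\|_{L^2}$, we get $\mathcal I\lesssim\tau_1^2E$ on the same interval.

\smallskip
\textbf{Second step: local rest frames}. Let $\varrho:=e^{\tau_1}$ and let $\{y_j\}$ be a maximal $\frac1{100}$-separated subset of $\mathbb H^3$. Set
\[
K_j:=\big\{\tau_1\le\tau\le\tau_1+\tfrac1{100},\ \operatorname{dist}(y,y_j)\le\tfrac1{100}\big\}.
\]
We keep only those $j$ for which $K_j$ meets the support of $v$. For each of them we use Lorentz coordinates in which $y_j=(1,0)$. The Lorentz factor is $O(\varrho)$, and in these coordinates
\[
K_j\subset\{\varrho\le t\le1.1\varrho,\ |x|\le0.1\varrho\}.
\]
Let $Q_j:=\{0.7\varrho\le t\le0.8\varrho,\ |x|\le0.6\varrho\}$. On $Q_j$ we have $\tau_1-2\le\tau\le\tau_1$ and $\operatorname{dist}(y,y_j)\lesssim1$. So the sets $Q_j$ have bounded overlap, and
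\[
\sum_j\iint_{Q_j}|\nabla_{t,x}v|^2+\varrho^{-2}v^2+F(v)\,dx\,dt\lesssim\int_{\tau_1-2}^{\tau_1}\mathcal I\,d\tau\lesssim\tau_1^2E .
\]
Let $\chi$ be a cutoff at scale $\varrho$ which equals $1$ on $|x|\le0.55\varrho$ and is supported in $|x|\le0.6\varrho$. We can choose $t_j\in[0.7\varrho,0.8\varrho]$ so that the energies $M_j:=\En(\chi v[t_j])$ satisfy
\[
\sum_jM_j\lesssim\varrho^{-1}\tau_1^2E\lesssim\varrho^{-3/4}E .
\]
By \eqref{Nboost}, $\Nw'_{M_j}(w)\lesssim\epsilon_1\varrho^{-c}$ for some $c>0$. If $\epsilon_1$ is small, Proposition \ref{ACL}(ii) thus applies, in these coordinates, to the solution $v_j$ of \eqref{Veq} with data $\chi v[t_j]$. By uniqueness in cones, $v_j=v$ on $K_j$. The vector field $t\partial_t+x\cdot\nabla$ is Lorentz invariant. Using Hardy's inequality for the undifferentiated term, we obtain
\[
\iint_{K_j}|G|\,|t\partial_tv+x\cdot\nabla v+v|\,dx\,dt\lesssim\epsilon_1\varrho^{-c}M_j^{1/2}\cdot\varrho M_j^{1/2}.
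\]
Summing over $j$ gives
\[
W(\tau_1+\tfrac1{100})-W(\tau_1)\lesssim\epsilon_1\tau_1^2e^{-c\tau_1}E .
\]

\smallskip
\textbf{Third step: conclusion}. The last bound is summable over $\tau_1=1+\frac k{100}$, $k\ge0$. If $\epsilon_1$ is small, induction on $k$ shows that \eqref{Boot} holds for all $\tau_1$. Integrating \eqref{Dder} and using $\mathcal D\ge0$, we get
\[
(p-3)\iint_{\tau\ge1}F(v)\,dx\,dt\lesssim E .
\]
The rest of the support in $t\ge1$ is bounded. \qed

\section{Proof of the level set estimates for small energy}\label{sec:small}

From now on $3\le p<5$. We abbreviate $\Lambda_\delta(v):=\Lambda_\delta(v,1)$, with $I=\R$.

Let $\mathcal S$ be the set of continuous functions $v\in H^2_{\rm loc}(\R^{1+3})$ which are supported in some region $|x|\le|t|+R$ and satisfy $G:=\Box v+f(v)\in C_c^\infty(\R^{1+3})$. This class is invariant under \eqref{Scal} and under Lorentz transformations. Since $\Box v\in H^1_{\rm loc}$, we have $v[\cdot]\in C(\R;H^2\times H^1)$ in every frame. Conversely, by Proposition \ref{EnSol}, compactly supported $H^2\times H^1$ data and $G\in C_c^\infty$ produce an element of $\mathcal S$.

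A \emph{frame} is a future directed unit vector $U$ for the form $\langle X,Y\rangle=X^0Y^0-\vec X\cdot\vec Y$. The original frame is $U_0=(1,0)$, and $\gamma_U:=\langle U,U_0\rangle$. By \emph{$U$-coordinates} we mean Lorentz coordinates in which $U=\partial_t$. The quantities $\Lambda_\delta$ and $\|G\|_{L^1L^2}$ will \emph{always} refer to the original coordinates.

The stress-energy tensor is
\[
T(X,Y):=(Xv)(Yv)-\langle X,Y\rangle\ell,\qquad\ell:=\tfrac12(\partial_tv)^2-\tfrac12|\nabla v|^2-F(v).
\]
It is nonnegative when $X$ and $Y$ are future directed and causal. We define
\[
\Sz_U(v):=\sup_\Sigma\int_\Sigma T(U,n_\Sigma)+\gamma_U\|G\|_{L^1L^2}^2,
\]
where $\Sigma$ runs over spacelike hyperplanes, with future unit normal $n_\Sigma$ and the induced measure. The vectors $2\gamma_UU-U_0$ and $2\gamma_UU_0-U$ are future directed and causal. So $T(U,U)$ and $T(U_0,U_0)$ are both at most $2\gamma_UT(U,U_0)$. Consequently, on every time slice $\Sigma_0$ of the original coordinates,
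\begin{equation}\label{Lab}
\int_{\Sigma_0}T(U,U)+T(U_0,U_0)\lesssim\gamma_U\Sz_U(v),\quad\text{and hence}\quad\iint|G|\,T(U,U)^{1/2}\lesssim\Sz_U(v).
\end{equation}
By the divergence theorem, the integrals of $T(U,n_\Sigma)$ over two hyperplanes differ by at most $\iint|G\,Uv|\lesssim\|G\|_{L^1L^2}(\gamma_U\Sz_U(v))^{1/2}$. Therefore, for any single spacelike hyperplane $\Sigma$,
\begin{equation}\label{One}
\Sz_U(v)\lesssim\int_\Sigma T(U,n_\Sigma)+\gamma_U\|G\|_{L^1L^2}^2 .
\end{equation}
In the same way, the energies of a free wave in the frames $U$ and $U_0$ differ by a factor at most $2\gamma_U$.

Following Morawetz and Strauss \cite{ms}, we combine the retarded fundamental solution with the flux through cones. Let
\[
b_v(t,x):=\frac1{4\pi}\int\big(|v|^p\one_{|v|\le1}\big)(t-|y|,x+y)\,\frac{dy}{|y|},\qquad H:=f(v)\one_{|v|>1}.
\]
The function $b_v$ does not depend on the frame. If $\Box\psi=G-H$ and $\psi$ has the same data as $v$ on a spacelike hyperplane, then
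\begin{equation}\label{Kir}
|v-\psi|\le b_v\quad\text{in the future of that hyperplane.}
\end{equation}
In $U$-coordinates the region $|y|\le R$ contributes at most $R^2$ to $b_v$. By H\"older's inequality, \eqref{Flux} and \eqref{Lab}, the region $|y|\ge R$ contributes
\begin{equation}\label{Far}
O\big(\Sz_U(v)^{\frac p{p+1}}R^{-\frac{p-2}{p+1}}\big).
\end{equation}

\begin{lem}[\textbf{Small energy}]\label{Small}
There is $c_0=c_0(p)\in(0,1)$ such that, if $v\in\mathcal S$ and $\Sz_U(v)\le E\le c_0$, then $b_v\le\frac14$ and
\[
\Lambda_\delta(v)\lesssim\gamma_U^{1-\delta+\epsilon}E^{1+3\delta}\qquad(0<\delta\le1,\ \epsilon>0).
\]
\end{lem}

\begin{proof}
The bound on $b_v$ follows from \eqref{Far} with $R=\frac14$. Take a $U$-time $t_0$ earlier than the support of $G$, and define $\psi$ as in \eqref{Kir} with data at $t_0$. For $t\ge t_0$ we have $|v|\le2|\psi|$ on $\{|v|>1\}$, so $|H|\le32|\psi|^5$. Let $Z(t_1)$ be the $L^1L^2$ norm of $H$ on $[t_0,t_1]$ in $U$-coordinates.

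Apply Duhamel's formula to $G$ in the original coordinates and to $H$ in $U$-coordinates. On $[t_0,t_1]$ this bounds $|\psi|$ by an integral of absolute values of free waves, whose $\Hs^1$ norms in $U$-coordinates have total $O(E^{1/2}+Z(t_1))$. The $L^5L^{10}$ estimate in $U$-coordinates gives $Z\lesssim(E^{1/2}+Z)^5$. By continuity $Z(\infty)\lesssim E^{1/2}$ if $c_0$ is small.

Now let $\phi$ be a free wave of unit energy in the frame $U$. Its $L^8_{t,x}$ norm is $O(1)$ by Lorentz invariance. Its $1$-admissible norms in the original coordinates are $O(\gamma_U^{1/2})$. Let $q=2+6\delta$ and $r=q/\delta$, so that $(q,r)$ is $1$-admissible. Interpolation between $(8,8)$ and a $1$-admissible pair close to $(2,\infty)$ gives
\[
\|\phi\|_{L^qL^r}^q\lesssim\gamma_U^{\frac{8-q}6+\epsilon}=\gamma_U^{1-\delta+\epsilon}.
\]
We apply Minkowski's and Chebyshev's inequalities to $\psi$ and let $t_0\to-\infty$.
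\end{proof}

\section{Proof of an interaction Morawetz inequality}\label{sec:mor}

In this section $v\in\mathcal S$, $\Sz_U(v)\le E$ and $E\ge c_0$. We work in $U$-coordinates. Put
\[
e:=T(U,U),\qquad J:=-\partial_tv\,\nabla v,\qquad\Pi:=\nabla v\otimes\nabla v+\ell\,\mathrm{Id},\qquad\nu(t):=\int|G|e^{1/2}dx .
\]
Then $\int e\,dx\le E$, $|J|+F(v)\le e$ and $|\Pi|\lesssim e$. By \eqref{Lab}, $\int\nu\,dt\lesssim E$. The equation gives
\begin{gather}
\partial_te+\dv J=G\partial_tv,\qquad\partial_tJ+\dv\Pi=-G\nabla v,\label{Cons}\\
\ell=\tfrac14\Box(v^2)+\tfrac{p-1}2F(v)-\tfrac12vG .\label{Lag}
\end{gather}
The \emph{mass} of a ball $B\subset\R^3$ at time $t$ is
\[
\mathfrak m(t,B):=\Big(\Big(\int_Be\,dx\Big)^2-\Big|\int_BJ\,dx\Big|^2\Big)^{1/2}.
\]
Let $\beta:=\kappa/40$. We call $(t_0,x_0)$ \emph{$\rho$-massive} if $\mathfrak m(t,B(x_0,20\rho))\ge E\rho^{-\beta}$ for all $|t-t_0|\le2\rho$.

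\begin{prop}[\textbf{Interaction Morawetz inequality}]\label{Mor}
If $\rho$ exceeds a constant depending on $p$, then every $\frac\rho2$-separated set of $\rho$-massive points of $\R^4$ has $O(\rho^{2\beta})$ elements.
\end{prop}

\begin{proof}
For large $\lambda$ let $\theta=\theta(\lambda):=\lambda^{-\kappa/10}$ and $h:=\theta\lambda$. Fix a mollifier $\varphi=\chi^4$ on $\R^4$, with $\chi\ge0$ smooth and supported in the unit ball. A bar denotes convolution with $h^{-4}\varphi(\cdot/h)$. Let $\alpha_\lambda(x):=(\lambda^2+|x|^2)^{1/2}$ and
\[
M_\lambda(t):=\iint e(t,y)\,J(t,x)\cdot\nabla\alpha_\lambda(x-y)\,dx\,dy .
\]
This also makes sense for $\lambda=0$, and $|M_0|\le E^2$. Let $\widetilde M_\lambda$ be the same expression with $\bar e,\bar J$ in place of $e,J$.

\smallskip
\textbf{First step: positivity after averaging}. Since $p\ge3$, we have $|\Box\varphi|\lesssim\chi^2\lesssim\varphi^{2/(p+1)}$. The inequalities of H\"older and Young give
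\[
|\overline{\Box(v^2)}|\le Ch^{-2}\bar F^{\frac2{p+1}}\le\bar F+C'h^{-3-\kappa}.
\]
By \eqref{Lag},
\begin{equation}\label{Lbar}
\bar\ell\ge\tfrac34\bar F-\zeta,\qquad\zeta:=C'h^{-3-\kappa}+\overline{|vG|}.
\end{equation}
Put $\widetilde\Pi:=\bar\Pi+\zeta\,\mathrm{Id}$. For $(\xi_0,\xi)\in\R^{1+3}$ we have
\[
\xi_0^2e+2\xi_0\,\xi\cdot J+\Pi(\xi,\xi)=(\xi_0\partial_tv-\xi\cdot\nabla v)^2+(|\xi|^2-\xi_0^2)\ell .
\]
If $|\xi|\le|\xi_0|$, this equals $T(X,X)$ for a causal vector $X$, so it is nonnegative. If $|\xi|\ge|\xi_0|$, its average is at least $-\zeta|\xi|^2$ by \eqref{Lbar}. Thus the quadratic form with coefficients $\bar e,\bar J,\widetilde\Pi$ is nonnegative. In particular $\widetilde\Pi\ge0$ and $(\bar J\cdot\xi)^2\le\bar e\,\widetilde\Pi(\xi,\xi)$. It follows that the matrix
\[
Q(x,y):=\tfrac12\big[\bar e(y)\widetilde\Pi(x)+\bar e(x)\widetilde\Pi(y)-\bar J(x)\otimes\bar J(y)-\bar J(y)\otimes\bar J(x)\big]
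\]
is positive semidefinite at each time. From $\tr\Pi=e+2\ell-2F$ and \eqref{Lbar} we get $\tr\widetilde\Pi\ge\bar e-\frac12\bar F$. Moreover
\[
\mu(x,y):=\bar e(x)\bar e(y)-\bar J(x)\cdot\bar J(y)\ge\bar e(y)\big(\bar e(x)-|\bar J(x)|\big)\ge\bar e(y)\bar F(x),
\]
and likewise with $x$ and $y$ exchanged. Therefore $\tr Q\ge\frac12\mu\ge0$.

\smallskip
\textbf{Second step: monotonicity at one scale}. By \eqref{Cons},
\[
\widetilde M_\lambda'=\iint\nabla^2\alpha_\lambda(x-y):\big[\bar e(y)\bar\Pi(x)-\bar J(x)\otimes\bar J(y)\big]dx\,dy+O(E\bar\nu).
\]
We have $0\le\nabla^2\alpha_\lambda\le\alpha_\lambda^{-1}\mathrm{Id}$ everywhere, and $\nabla^2\alpha_\lambda\gtrsim\lambda^{-1}\mathrm{Id}$ on $|x|\le50\lambda$. Let $R:=\lambda\theta^{-2}$. The region $|x-y|>R$ contributes $O(\theta^2\lambda^{-1}E^2)$. In the region $|x-y|\le R$ we symmetrize and replace the bracket by $Q$, with an error
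\[
O\Big(\iint_{|x-y|\le R}\frac{\bar e(y)\zeta(x)}{\alpha_\lambda(x-y)}\,dx\,dy\Big).
\]
The constant part of $\zeta$ contributes $ER^2h^{-3-\kappa}=E\theta^{3-\kappa}\lambda^{-1}\lesssim\theta^2\lambda^{-1}E^2$. For the other part we use
\[
\frac{|v|}\alpha\le|v|^{\frac{p+1}2}+\alpha^{-\frac{p+1}{p-1}}\qquad(\alpha>0).
\]
It contributes $O\big(E\bar\nu+\int\overline{|G|}\,(k*\bar e)\,dx\big)$, where $k:=\alpha_\lambda^{-\frac{p+1}{p-1}}$ and the convolution is in $x$. We have $\|k\|_{L^2}^2\lesssim\lambda^{-\kappa}$, and $(k*e)^2\le E\,(k^2*e)$ by the Cauchy--Schwarz inequality. Any translate of a time slice of the original coordinates is again such a slice. So by \eqref{Lab} the $L^2$ norm of $k*\bar e$ on each of these slices is $O(\gamma_U^{1/2}\lambda^{-\kappa/2}E)$. Hence
\[
\iint_{\R^4}\overline{|G|}\,(k*\bar e)\lesssim\lambda^{-\kappa/2}E^{3/2}\lesssim\theta E^2 .
\]
Altogether, if $0\le t_2-t_1\lesssim\lambda/\theta$, then
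\begin{multline}\label{Mono}
\widetilde M_\lambda(t_2)-\widetilde M_\lambda(t_1)\ge\frac c\lambda\int_{t_1}^{t_2}\iint_{|x-y|\le50\lambda}\mu\,dx\,dy\,dt\\
-C\theta E^2-CE\int_{t_1-\lambda}^{t_2+\lambda}\nu\,dt .
\end{multline}

\smallskip
\textbf{Third step: change of scale}. We claim that for every interval $I$ with $|I|\gtrsim\lambda/\theta$,
\begin{equation}\label{Comp}
\Big|\frac1{|I|}\int_I(\widetilde M_\lambda-M_0)\,dt\Big|\lesssim\theta E^2 .
\end{equation}
Since $|\alpha_\lambda-\alpha_0|\le\lambda$, the equations \eqref{Cons} give
\[
\frac d{dt}\iint(\alpha_\lambda-\alpha_0)(x-y)\,e(x)e(y)\,dx\,dy=2(M_\lambda-M_0)+O(\lambda E\nu).
\]
Hence $|\int_I(M_\lambda-M_0)\,dt|\lesssim\lambda E^2$. Next, $\widetilde M_\lambda(t)$ is an average of the quantities
\[
\iint e(t',y)J(t'',x)\cdot\nabla\alpha_\lambda(x-y+\xi)\,dx\,dy,\qquad|t'-t|,|t''-t|\le h,\quad|\xi|\le2h .
\]
By \eqref{Cons}, their derivatives in $t',t'',\xi$ are $O(\lambda^{-1}E^2+E\nu(t')+E\nu(t''))$. Thus $|\widetilde M_\lambda-M_\lambda|(t)\lesssim\theta E^2+E\int_{t-h}^{t+h}\nu$. The last term has integral $O(hE^2)$, and \eqref{Comp} follows.

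\smallskip
\textbf{Fourth step: summation}. Let $Z$ be a $\frac\rho2$-separated set of $\rho$-massive points, with $1\le n<\infty$ elements. Let $Z'\subset\R$ be the set of their times. Put
\[
d_0:=\rho/\theta(\rho),\qquad d(t):=d_0+\tfrac1{10}\operatorname{dist}(t,Z').
\]
Starting far to the left of $Z'$, define $t_{i+1}:=t_i+d(t_i)$ and $I_i:=[t_i,t_{i+1})$. Consecutive intervals have comparable lengths. An interval that meets $Z'$ has length at most $2d_0$. For each $j\ge0$ there are $O(n)$ intervals of length comparable to $2^jd_0$, because they lie within $O(2^jd_0)$ of $Z'$. Set $\lambda_i:=\rho$ if $|I_i|\le2d_0$, and otherwise define $\lambda_i$ by $\lambda_i/\theta(\lambda_i)=|I_i|$. Then $\lambda_i\ge\rho$ and
\[
\sum_i\theta(\lambda_i)\lesssim n\,\theta(\rho)=n\rho^{-4\beta}.
\]

Let $(t_z,x_z)\in Z$, $B:=B(x_z,21\rho)$ and $|t-t_z|\le\rho$, and take $\lambda=\rho$. The vector $\int_B(\bar e,\bar J)(t)\,dx$ is an average of vectors $\int_{B'}(e,J)(t')\,dx$ with $B'\supset B(x_z,20\rho)$ and $|t'-t_z|\le2\rho$. The Minkowski length is concave and superadditive on the forward cone. Therefore
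\[
\iint_{B\times B}\mu\,dx\,dy\ge E^2\rho^{-2\beta}.
\]
The cylinders $[t_z-\rho,t_z+\rho]\times B$ have bounded overlap.

Let $n_i$ be the number of points of $Z$ with time in $I_i$, and let $A_i$ be the mean of $M_0$ over $I_i$. We apply \eqref{Mono} with $\lambda=\lambda_i$, average its two endpoints over $I_{i-2}$ and $I_{i+2}$, and use \eqref{Comp}. This gives
\[
A_{i+2}-A_{i-2}\ge c\,n_iE^2\rho^{-2\beta}-C\theta(\lambda_i)E^2-CE\int_{I_{i-3}\cup\dots\cup I_{i+3}}\nu\,dt .
\]
Sum over a finite range of $i$ that covers $Z'$. The left side telescopes to $O(E^2)$, and we get $n\rho^{-2\beta}\lesssim1+n\rho^{-4\beta}$. For large $\rho$ the last term is absorbed.
\end{proof}

\section{Proof of the level set estimates for large energy}\label{sec:large}

A \emph{$U$-ball} $\mathbf B(z,\rho)$ is a closed Euclidean ball of $\R^4$ in $U$-coordinates.

\begin{lem}[\textbf{Covering by balls of smaller energy}]\label{Cover}
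There is $C_1\ge1$ such that the following holds for all sufficiently large dyadic $\rho_0$. Let $0\ne v\in\mathcal S$, $\Sz_U(v)\le E$ and $E\ge c_0$. Then $\R^4$ is covered by $O(\rho_0^{2\beta})$ \emph{exceptional} $U$-balls of radius $\rho_0$ together with, for each dyadic $\rho\ge\rho_0$, $O(\rho^{2\beta})$ \emph{light} $U$-balls of radius $\rho$. For each light ball $\mathbf B(z,\rho)$ there are $\tilde v\in\mathcal S$ and a frame $U'$ with
\[
\tilde v=v\ \text{ on }\mathbf B(z,2\rho),\qquad\Sz_{U'}(\tilde v)\le C_1E\rho^{-\beta},\qquad\gamma_{U'}\le2\rho^\beta\gamma_U .
\]
The constants do not depend on $\rho_0$.
\end{lem}

\begin{proof}
Call $z$ \emph{$\rho$-heavy} if it is $\rho$-massive or if
\[
\gamma_U\|G\one_{\mathbf B(z,20\rho)}\|_{L^1L^2}^2\ge E\rho^{-2\beta}.
\]
For balls $\mathbf B_j$ with bounded overlap, Minkowski's inequality gives $\sum_j\|G\one_{\mathbf B_j}\|_{L^1L^2}^2\lesssim\|G\|_{L^1L^2}^2$. Together with Proposition \ref{Mor}, this shows that a $\frac\rho2$-separated set of $\rho$-heavy points has $O(\rho^{2\beta})$ elements.

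Every point is $\rho$-heavy for large $\rho$. This is clear if $G\ne0$. If $G=0$, the total mass is conserved and positive, and for large $\rho$ the balls in the definition of a massive point contain the support of $v(t)$.

We cover the $\rho_0$-heavy points by the exceptional balls. For dyadic $\rho\ge\rho_0$, consider the points which are $2\rho$-heavy but not $\rho$-heavy. A maximal $\rho$-separated subset of them provides the centers of the light balls of radius $\rho$. All these balls together cover $\R^4$.

Let $z=(t_0,x_0)$ be the center of a light ball, and put $m:=E\rho^{-\beta}$ and $B:=B(x_0,20\rho)$. There is $t_1$ with $|t_1-t_0|\le2\rho$ and $\mathfrak m(t_1,B)\le m$. Let $\omega$ be a unit vector in the direction of $\int_BJ(t_1)\,dx$, and let $P_\pm:=\int_B(e\pm\omega\cdot J)(t_1)\,dx$. Then $P_+P_-\le m^2$ and $P_-\le P_+\le2E$. In $U$-coordinates define
\[
L:=\max(1,P_+/m)\le2\rho^\beta,\qquad U':=\tfrac12\big(L+L^{-1},(L-L^{-1})\omega\big).
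\]
Since $LU-U'$ is future directed and causal, $\gamma_{U'}\le L\gamma_U$. Also
\[
\int_BT(U',U)(t_1)\,dx=\tfrac12\big(LP_-+L^{-1}P_+\big)\le m .
\]

Let $\chi$ and $\tilde\chi$ be smooth cutoffs at scale $\rho$, equal to $1$ on $B(x_0,10\rho)$ and $\mathbf B(z,10\rho)$, and supported in $B$ and $\mathbf B(z,20\rho)$ respectively. Let $\tilde v\in\mathcal S$ have data $\chi v[t_1]$ at time $t_1$ and forcing term $\tilde\chi G$. By finite speed of propagation $\tilde v=v$ on $\{|x-x_0|+|t-t_1|\le6\rho\}$, which contains $\mathbf B(z,2\rho)$.

The density $T(U',U)$ is the sum of $\frac12(L+L^{-1})F(v)$ and a nonnegative quadratic form in $\nabla_{t,x}v$ of norm $O(L)$. Furthermore $\rho^{-2}v^2\lesssim F(v)+\rho^{-3-\kappa}$. So at time $t_1$ the integral of this density for $\tilde v$ is at most
\[
2m+CL\rho^{-2}\int_Bv^2\,dx\lesssim m+L\rho^{-\kappa}\lesssim m,
\]
where we used $E\ge c_0$ and $2\beta<\kappa$. Finally $\gamma_{U'}\|\tilde\chi G\|_{L^1L^2}^2\le LE\rho^{-2\beta}\le2m$. Now \eqref{One} gives $\Sz_{U'}(\tilde v)\lesssim m$.
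\end{proof}

We now prove Proposition \ref{Level}. Since $\delta\le1$, the quantity $\Lambda_\delta(v)$ is at most the sum of the contributions of the sets in any covering. A $U$-ball of radius $\rho_0$ has volume $O(\rho_0^4)$ and spans a time $O(\gamma_U\rho_0)$ in the original coordinates. By H\"older's inequality, the exceptional balls contribute at most $C(\rho_0)\gamma_U^{1-\delta}$. We always take $\rho_0$ so large that $C_1\rho_0^{-\beta}\le\frac12$. We can then argue by induction on the least integer $k\ge0$ with $E\le2^kc_0$, for all $v$ and all frames at once.

\smallskip
\textbf{First step: $\delta>\frac12$}. Let $0<\epsilon\le2\delta-1$. We claim that for all $E>0$, all frames $U$ and all $v\in\mathcal S$ with $\Sz_U(v)\le E$,
\begin{equation}\label{Ind1}
\Lambda_\delta(v)\le C_*\gamma_U^{1-\delta+\epsilon}E^{3-\delta+2\epsilon}.
\end{equation}
For $E\le c_0$ this follows from Lemma \ref{Small}, because $3-\delta+2\epsilon\le1+3\delta$. For larger $E$, the induction hypothesis bounds the contribution of the light balls by
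\[
C\sum_{\rho\ge\rho_0}\rho^{2\beta}C_*(\rho^\beta\gamma_U)^{1-\delta+\epsilon}(E\rho^{-\beta})^{3-\delta+2\epsilon}=CC_*\gamma_U^{1-\delta+\epsilon}E^{3-\delta+2\epsilon}\sum_{\rho\ge\rho_0}\rho^{-\beta\epsilon}.
\]
We choose $\rho_0$ so that this is at most half of the right side of \eqref{Ind1}. We then choose $C_*$ so that the other half covers the exceptional balls. This proves \eqref{Ind1}.

Use \eqref{Ind1} for $E\ge c_0$ and Lemma \ref{Small} for $E\le c_0$, both with $\epsilon=\delta-\frac12$. We obtain $\Lambda_\delta(v)\lesssim\gamma_U^{1/2}E^{1+3\delta}$ for every $E$. Let $v^\eta$ be the rescaling \eqref{Scal} of $v$ with $\lambda=\eta^{-(p-1)/2}$. Then
\begin{equation}\label{Resc}
\Lambda_\delta(v,\eta)=\eta^{-\frac{p-1}2(1+3\delta)}\Lambda_\delta(v^\eta),\qquad\Sz_U(v^\eta)=\eta^{-\frac{5-p}2}\Sz_U(v).
\end{equation}
Hence
\begin{equation}\label{Weak}
\Lambda_\delta(v,\eta)\lesssim\gamma_U^{1/2}\eta^{-2-6\delta}E^{1+3\delta}\qquad(\tfrac12<\delta\le1,\ \eta>0).
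\end{equation}

\smallskip
\textbf{Second step: arbitrary $\delta$}. We claim that for $0<\delta\le1$, $E\ge c_0$ and $\Sz_U(v)\le E$,
\begin{equation}\label{Ind2}
\Lambda_\delta(v)\le C_*\gamma_U^{1+3\delta}E^{3+4\delta}.
\end{equation}
The induction hypothesis applies to the light balls with $C_1E\rho^{-\beta}>c_0$. They contribute at most
\[
CC_*\gamma_U^{1+3\delta}E^{3+4\delta}\sum_{\rho\ge\rho_0}\rho^{-\beta\delta},
\]
which is at most half of the right side of \eqref{Ind2} for large $\rho_0$. The exceptional balls are treated as before. It remains to show, without the induction hypothesis, that the union $\Omega$ of the other light balls contributes $O(\gamma_U^{1+3\delta}E^{3+4\delta})$.

On such a ball we have $E\le\rho^\beta$ and $\Sz_{U'}(\tilde v)\le c_0$. In $U$-coordinates the region $|y|\le\rho/2$ contributes to $b_v$ at most $b_{\tilde v}$, and $b_{\tilde v}\le\frac14$ by Lemma \ref{Small}. By \eqref{Far} the rest contributes $O(\rho^{(\beta p-p+2)/(p+1)})$, which is at most $\frac14$ for large $\rho_0$. Thus $b_v\le\frac12$ on $\Omega$.

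For the rest of this step we use the original coordinates. Let $\frac1r=\frac12+\frac\delta6$, so that $L^r\subset\dot H^{-\delta/2}$. By \eqref{Weak}, summing over dyadic $\eta$,
\[
\|H\|_{L^1L^r}\lesssim\sum_{\eta\ge1}\eta^p\Lambda_{1/r}(v,\eta)\lesssim\gamma_U^{1/2}E^{\frac52+\frac\delta2}\sum_{\eta\ge1}\eta^{p-5-\delta}\lesssim(\gamma_UE)^{1/2}E^{2+\frac\delta2}.
\]
Divide any half-line $[t_0,\infty)$ into $O(E^{2+\delta/2})$ intervals on each of which $\|H\|_{L^1L^r}\le(\gamma_UE)^{1/2}$. On one such interval let $\psi_1$ solve $\Box\psi_1=G$ with the data of $v$ at the left endpoint. Let $\psi_2$ solve $\Box\psi_2=-H$ with zero data there. Put
\[
q_1:=2+6\delta,\qquad q_2:=\frac{2+6\delta}{1+\delta}.
\]
The pair $(q_1,q_1/\delta)$ is $1$-admissible, and the pair $(q_2,q_2/\delta)$ is $(1-\frac\delta2)$-admissible. By \eqref{Lab} and the Strichartz estimates,
\[
\|\psi_i\|_{L^{q_i}L^{q_i/\delta}}\lesssim(\gamma_UE)^{1/2},\qquad i=1,2 .
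\]
By \eqref{Kir}, at each point of $\Omega$ where $|v|>1$ we have $|\psi_1|>\frac14$ or $|\psi_2|>\frac14$. So each interval contributes $O((\gamma_UE)^{1+3\delta})$ by Chebyshev's inequality. Summing over the intervals and letting $t_0\to-\infty$ gives the required bound. This proves \eqref{Ind2}.

\smallskip
\textbf{Third step: conclusion}. Let $v$ be as in Proposition \ref{Level}. Approximate its data at one time, and $G\one_I$, by smooth compactly supported functions. The corresponding solutions lie in $\mathcal S$, satisfy $\Sz_{U_0}\lesssim1$ by \eqref{One}, and converge to $v$ in $L^6$ at each time of $I$. By Fatou's lemma it suffices to prove the estimates for $v\in\mathcal S$ with $\Sz_{U_0}(v)\lesssim1$.

For $\eta\le1$, \eqref{Resc} and \eqref{Ind2} give \eqref{Lb}, since
\[
\tfrac{p-1}2(1+3\delta)+\tfrac{5-p}2(3+4\delta)\le7-p+7\delta .
\]
Likewise \eqref{Resc} and \eqref{Ind1} with $\delta=1$ give \eqref{Lc}, since $2(p-1)+(5-p)=p+3$. For $\delta>\frac12$, \eqref{La} is \eqref{Weak}. For arbitrary $\delta$ and large $\eta$, \eqref{La} follows from \eqref{Resc} and Lemma \ref{Small}. For $1\le\eta\lesssim1$ it follows from \eqref{Lb} at $\eta=1$. \qed

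\end{document}
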